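# Perfect 1-factorizations of sparse pseudorandom graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A 1-factorization of a graph is *perfect* if every two of its perfect matchings form a Hamilton cycle. Kotzig conjectured that complete graphs of even order have such factorizations, and Wormald conjectured the same for random regular graphs. We prove that they exist in all sparse pseudorandom graphs of even order: there are absolute constants $C,c>0$ such that every $(n,d,\lambda)$-graph with $n$ even, $d/\lambda\ge C$ and $d\le n^c$ has a perfect 1-factorization. The degree may be constant, and nothing is assumed about short cycles.

Under the same spectral condition, Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov found an approximate Hamilton decomposition and conjectured that an exact one exists. For sparse graphs of even order, our theorem proves a much stronger statement: every way of pairing up the $d$ matchings gives a Hamilton decomposition.

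## 1 Introduction

Which properties of random regular graphs are forced by their eigenvalues? Hamiltonicity has long been a test case for this question. An *$(n,d,\lambda)$-graph* is an $n$-vertex $d$-regular graph, with $d\ge1$, in which every adjacency eigenvalue except the largest has absolute value at most $\lambda$. Settling a conjecture of Krivelevich and Sudakov, Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [12] showed that such a graph is Hamiltonian once $d/\lambda$ exceeds an absolute constant. For polylogarithmic degrees a much smaller spectral gap suffices, by work of Bradač and Janzer [7] and Müyesser [23].

Random regular graphs of fixed even degree $d\ge4$ even decompose into Hamilton cycles with high probability [21]. The following approximate counterpart is due to Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov.

**Theorem 1.1 ([11]).** *Given $\varepsilon>0$, if $d/\lambda$ is sufficiently large, then every $(n,d,\lambda)$-graph has $(1-\varepsilon)d/2$ edge-disjoint Hamilton cycles.*

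They conjectured that, for even $d$, a large constant spectral ratio forces an exact Hamilton decomposition. For decompositions into perfect matchings, Ferber and Jain [14] obtained an exact result when $n$ is even, $d$ is large and $\lambda\le d^{1-\varepsilon}$.

### 1.1 Perfect 1-factorizations

A *1-factorization* is a partition of the edges into perfect matchings. It is *perfect* if the union of any two of them is a Hamilton cycle. For even $n$ and $d$, a Hamilton decomposition asks this of $d/2$ pairs of matchings, whereas a perfect 1-factorization asks it of all $\binom d2$ pairs.

In 1963, Kotzig [22] conjectured that $K_n$ has a perfect 1-factorization for every even $n\ge4$. The known infinite families are algebraic, and require $n-1$ or $n/2$ to be prime [22, 4]. Cheng and Sgueglia [9] recently found $(1-o(1))n$ perfect matchings in $K_n$ that pairwise form Hamilton cycles. In $G(n,p)$, Glock and Sgueglia [17] found any fixed number of such matchings when $p$ is a large multiple of $\log n/n$, and Glock, Lichev and Sgueglia [16] proved a hitting-time version. Wormald [26] conjectured that, for fixed $d\ge3$, a random $d$-regular graph of even order has a perfect 1-factorization with high probability. The cubic case is due to Janson [20].

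Our main result is that, in sparse graphs, the spectral condition for Hamiltonicity already gives a perfect 1-factorization.

**Theorem 1.2.** *There are constants $C,c>0$ such that every $(n,d,\lambda)$-graph with $n$ even, $d/\lambda\ge C$ and $d\le n^c$ has a perfect 1-factorization.*

In particular, the conjecture from [11] holds when $n$ is even and $d\le n^c$. We do not treat odd orders or larger degrees. Removing the bound on $d$ from Theorem 1.2 would prove Kotzig's conjecture for all large $n$.

### 1.2 Applications

With high probability, random $d$-regular graphs in our range have $\lambda=O(\sqrt d)$ [8], and Cayley graphs with $C'\log n$ random generators have large spectral ratio when $C'$ is large [1]. We therefore obtain Wormald's conjecture for large degrees, along with versions for growing degrees and for Cayley graphs.

**Corollary 1.3.** *There are constants $C',c>0$ such that, for even $n$, the following graphs have a perfect 1-factorization with high probability:*

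1. *a random $d$-regular graph on $n$ vertices, where $C'\le d\le n^c$;*
2. *the Cayley graph of any group of order $n$ generated by $C'\log n$ random elements and their inverses.*

The *acyclic chromatic index* $a'(G)$ is the least number of colours in a proper edge-colouring with no two-coloured cycle. It is conjectured that $a'(G)\le\Delta(G)+2$ for every graph (see [3]). Nešetřil and Wormald [24] proved that it is $d+1$ for random $d$-regular graphs of fixed degree.

**Corollary 1.4.** *Every graph $G$ as in Theorem 1.2 has $a'(G)=d+1$.*

Indeed, $d$ colours never suffice. Since $n>4d^2$, we can greedily choose an induced matching with one edge from each factor of a perfect 1-factorization. Giving it a new colour leaves no two-coloured cycle.

### 1.3 Brief proof overview and organization

**Removing short cycles.** In Section 3 we partition $G$ into regular expanders whose degree $r=2^h$ is an absolute constant. Each of them has logarithmic girth, even after adding a matching from an earlier one. It then suffices to factorize one such graph $H$ so that its factors are Hamiltonian with each other and with the matchings found earlier.

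**Colouring with a free boundary.** We colour most of $H$ in $h$ rounds. Each round decomposes the current classes into paths and colours these alternately at random. The paths end in a sparse set $W$ where no constraint is imposed. They are short enough for the local lemma to force every two-coloured cycle through a prepared set of vertices (Section 6). An absorber accepts whatever colours arrive at $W$ (Section 4).

**Merging cycles.** Beforehand, we embed many small subgraphs that can be recoloured. Each merges two cycles for one pair of colours and is harmless for all other pairs (Section 5). These finish the proof in Section 7.

Halving degrees along trails is a classical approach to edge-colouring [15]. Sorting networks were used as linking structures by Hyde, Morrison, Müyesser and Pavez-Signé [19], and then in [12, 11]. Absorption was applied to pairwise Hamiltonian matchings in [17].

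## 2 Tools and preliminaries

We use the usual hierarchy notation $a\ll b$, and omit floors and ceilings where they do not matter. We write $e(S,T)$ for the number of adjacent pairs in $S\times T$. A walk is *reduced* if it never uses an edge twice in succession.

### 2.1 Probabilistic estimates

The first lemma is the general local lemma [2], applied with $x_A/(1-x_A)=\mathbb P(A)e^{\beta|A|}$.

**Lemma 2.1.** *Consider finitely many events, each event $A$ being determined by $|A|\ge1$ members of a family of independent variables. Suppose that, for some $\beta>0$, every variable $x$ satisfies $\sum_{A\ni x}\mathbb P(A)e^{\beta|A|}\le\beta$. Then some outcome avoids all the events. In particular, it suffices that $|A|\le L$ for all $A$ and $\sum_{A\ni x}\mathbb P(A)\le1/(3L)$ for all $x$.*

A random set $F$ is *$(p_x)$-spread* if $\mathbb P(Y\subset F)\le\prod_{y\in Y}p_y$ for every $Y$. Expanding the exponential moment shows that Chernoff's upper bound holds for such sets. That is, if $Y,Z$ are disjoint and $\sum_{x\in Z}p_x\le\mu$, then
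$$\mathbb P\big(Y\subset F,\ |F\cap Z|\ge\mu+t\big)\le e^{-t^2/(2\mu+t)}\prod_{y\in Y}p_y. \tag{1}$$

The next lemma lets us impose upper and lower bounds together. Its proof follows those of the lopsided local lemma [13] and its distributional form [18].

**Lemma 2.2.** *Let $0<\xi\le1/100$, and let $F$ contain each element $x$ of a finite set $X$ independently with probability $p_x$. Let some nonempty subsets of $X$ be forbidden. Let $\mathcal A$ be a family of decreasing events, where $A$ is determined by $F\cap X_A$ and each $x$ lies in at most three sets $X_A$. Suppose that*

1. *$\mathbb P(A)\exp(2\xi\sum_{x\in X_A}p_x)\le\xi$ for each $A\in\mathcal A$, and*
2. *for each $x$, every $((1+4\xi)p_y)$-spread random set includes a forbidden set containing $x$ with probability at most $\xi p_x$.*

*Then some outcome includes no forbidden set and avoids every event in $\mathcal A$.*

*Proof.* For $U\subset X$ and $\mathcal S\subset\mathcal A$, let $E(U,\mathcal S)$ be the event that $F\cap U$ includes no forbidden set and no event of $\mathcal S$ occurs. Let $z(U,\mathcal S)$ be its probability. We show by induction on $|U|+|\mathcal S|$ that
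$$z(U,\mathcal S\cup\{A\})\ge(1-\xi)z(U,\mathcal S),\qquad z(U\cup\{x\},\mathcal S)\ge(1-\xi p_x)z(U,\mathcal S).$$

The event $E(U\setminus X_A,\mathcal S)$ is increasing in the coordinates of $X_A$. Harris's inequality and induction give
$$\mathbb P(A\cap E(U,\mathcal S))\le\mathbb P(A)z(U\setminus X_A,\mathcal S)\le\mathbb P(A)z(U,\mathcal S)\prod_{x\in X_A}(1-\xi p_x)^{-1}\le\xi z(U,\mathcal S).$$
This proves the first inequality.

Given $Y$, form $\mathcal S'$ from $\mathcal S$ by deleting the at most $3|Y|$ events $A$ for which $X_A$ meets $Y$. Then $E(U,\mathcal S')$ is decreasing in the coordinates of $Y$, so
$$\mathbb P(Y\subset F,\ E(U,\mathcal S))\le\mathbb P(Y\subset F)z(U,\mathcal S')\le\mathbb P(Y\subset F)(1-\xi)^{-3|Y|}z(U,\mathcal S).$$
Thus $F$ conditioned on $E(U,\mathcal S)$ is $((1+4\xi)p_y)$-spread, and the second inequality follows from hypothesis 2. ∎

### 2.2 Expansion and factors

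We use two forms of Cheeger's inequality [10] for the normalized adjacency matrix of a graph. Call a set *$\phi$-expanding* if the number of edges leaving it is at least $\phi$ times its degree sum. If all sets with at most half the total degree are $\phi$-expanding, then the second eigenvalue is at most $1-\phi^2/2$. If all subsets of $U$ are $\phi$-expanding, then the principal submatrix on $U$ has norm at most $1-\phi^2/2$.

We also use the following consequence of Tutte's factor theorem [25]. Let $F$ be connected, and let $f:V(F)\to\mathbb N$ have even sum. Then $F$ has a spanning subgraph with degrees $f$ if, for all disjoint $S,T$ that are not both empty,
$$\sum_{v\in S}f(v)+\sum_{v\in T}(d_F(v)-f(v))-e(S,T)\ \ge\ \#\{\text{components of }F-S-T\}. \tag{2}$$

## 3 Partition into expanders of large girth

From now on, $r=2^h$ is a large absolute constant, $g=\kappa\log n$ and $\Lambda=\delta g$. Call a graph *thin* if any two paths $P,Q$ of length at most $g$ with the same ends satisfy $|E(P)\setminus E(Q)|\le\Lambda$. We will reduce Theorem 1.2 to the following statement.

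**Theorem 3.1.** *Let $1/n\ll\kappa\ll\delta\ll1/r\ll1$, with $n$ even. Let $H$ be an $r$-regular graph and $M_1,\dots,M_q$ be perfect matchings on the same $n$ vertices, all edge-disjoint, where $0\le q\le2^\Lambda$. Put $M_0=\emptyset$, and suppose that the following hold.*

- **A1** *$e_H(S,T)\le r|S||T|/n+r(|S|+|T|)/100$ for all $S,T$.*
- **A2** *Each $H\cup M_j$ has girth greater than $g$.*
- **A3** *The union of $H$ with any at most five of the $M_j$ is thin.*

*Then $H$ has a perfect 1-factorization in which every factor forms a Hamilton cycle with each of $M_1,\dots,M_q$.*

The reduction uses the main result of this section.

**Theorem 3.2.** *Let $c\ll\kappa\ll\theta\ll\delta\ll1/r\ll1$. Let $G$ be an $(n,d,\lambda)$-graph with $n$ even, $\lambda\le\theta d$ and $d\le n^c$. Put $m=\lceil d/r\rceil$ and $t=mr-d$. Then $G$ decomposes into spanning graphs $H_1,\dots,H_m$, where $H_s$ is $(r-1)$-regular for $2\le s\le t+1$ and $r$-regular otherwise. Writing $H_s^+=H_s\cup H_1$ in the first case and $H_s^+=H_s$ in the second, the following hold.*

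- **B1** *$e_{H_s}(S,T)\le r|S||T|/n+r(|S|+|T|)/200$ for all $s,S,T$.*
- **B2** *If $s'\le s$ and $M\subset H_{s'}^+$ is a matching, then $H_s^+\cup M$ has girth greater than $g$.*
- **B3** *The union of any six of the graphs $H_s^+$ is thin.*

*Proof.* Let $A$ be the adjacency matrix of $G$. The trace of $A^2$ gives $\lambda^2\ge d/2$, so $d\ge\theta^{-2}/2$ and $n\ge2^{1/c}$. We also have $d\le2^\Lambda$ and $3gd/n\le\theta^g$. The spectral decomposition therefore gives, for $j\le g$ and $|T|\le3g$,
$$A^j(u,v)\le2\theta^{j-2}d^{j-1}\quad(j\ge2),\qquad \big\|(A^j)|_{T\times T}\big\|\le2(\theta d)^j. \tag{3}$$

**Classes.** Fix a 10-regular graph $\Gamma$ on $[m]$ in which at least $|S|$ edges leave every set $S$ with $|S|\le m/2$ (see [6]). Put
$$b=10^4,\qquad \varepsilon=10^{-10},\qquad \xi=\varepsilon^3,\qquad k=d/(bm),$$
so that $r-1<bk\le r$. We will divide $E(G)$ into $bm$ *classes*. Each $s\in[m]$ has $b-5$ private classes, and each edge of $\Gamma$ has one class, shared by its ends. The graph $H_s$ will consist of the private classes of $s$ and part of each of its ten shared classes.

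Let $I_s$ be the set of classes that may contribute to $H_s^+$. Then $|I_s|\le3b$, and each class lies in at most $r+1$ sets $I_s$.

Call an edge *heavy* if it lies in more than $\theta^{1/2}d$ triangles, and *light* otherwise. By (3), each vertex meets at most $2\theta^{1/2}d$ heavy edges. Call $s$ *early* if $s\le\theta^{1/10}m$. In particular, $1,\dots,t+1$ are early.

**Choosing lists.** We first choose a set of pairs $(e,i)$, read as "class $i$ is in the list of $e$". Write $L_i$ for the graph of edges whose list contains $i$.

If $e$ is light, put $p_{e,i}=k^2/d$ for every $i$. If $e$ is heavy, distribute a total probability of $k$ equally among the private classes of early indices. Then $\sum_ip_{e,i}=k$ for every $e$, and $\sum_{e\ni v}p_{e,i}=k^2\pm\theta^{1/3}$ for every $v,i$. Heavy edges contribute at most $\theta^{1/3}$ to the last sum.

We apply Lemma 2.2. The decreasing events are that a list has fewer than $(1-\varepsilon)k$ members, or that a vertex has degree less than $(1-\varepsilon)k^2$ in some $L_i$. Chernoff's bound gives hypothesis 1. The following configurations are forbidden.

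- **F1** More than $(1+\varepsilon)k$ members of one list, or more than $(1+\varepsilon)k^2$ edges of one $L_i$ at one vertex.
- **F2** A connected bipartite subgraph of some $L_i$, with parts $S,T$ and more than $k^2|S||T|/n+\varepsilon k^2(|S|+|T|)$ edges.
- **F3** A cycle of length between $4$ and $g$, with classes from some $I_s\cup I_{s'}$.
- **F4** For a triangle $uvw$ of $G$, the edges $uv,uw$ with classes from some $I_s$, if $vw$ is heavy. If $vw$ is light, these two edges together with $vw$ in a class from some $I_{s'}$, where $s'\le s$.
- **F5** Two paths violating thinness, with classes from a union of six sets $I_s$.

Give $y=(e,i)$ the weight $w_y=(1+4\xi)p_y$, and give a set the product of its weights. The weights at one vertex in one class sum to at most $2k^2$. The weights of one edge in any $20b$ classes sum to at most $\theta^{-1/9}/d$. Fix $x=(e,i)$ with $p_x>0$. To verify hypothesis 2, we show that each type contributes at most $\xi w_x/10$.

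For F1 this follows from (1).

For F2, put $z=|S|+|T|$ and choose a spanning tree containing $x$, which determines $\{S,T\}$. These trees have total weight at most $w_x(8k^2)^z$. By the expander mixing lemma, the weights between $S$ and $T$ in class $i$ sum to at most $k^2|S||T|/n+\varepsilon k^2z/3$. By (1), the contribution is at most $w_x\sum_{z\ge2}(8k^2)^ze^{-\varepsilon^2k^2z/20}$, as required.

For F3 there are at most $2(r+1)m\le3d$ choices of $s,s'$. By (3), the contribution is at most
$$3dw_x\sum_{j\ge4}2\theta^{j-3}d^{j-2}(\theta^{-1/9}/d)^{j-1}\le\theta^{1/2}w_x.$$

For F4, the two-edge configurations contribute at most $4(r+1)\theta^{1/2-1/9}w_x$. If $e$ is light, the three-edge configurations contribute $O(\theta^{1/2-2/9})w_x$. If $e$ is heavy, then $e\ne vw$, so $s$ is early and hence so is $s'$. There are then at most $2\theta^{1/10}d$ choices of $s,s'$. Since $vw$ is light, the contribution is $O(\theta^{1/10}d\cdot bk^2\cdot bk^2/d)w_x$. All these bounds suffice, as $\theta\ll1/r$.

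For F5, let the paths be $P,Q$, with $|E(P)\setminus E(Q)|>\Lambda$. If $e\in Q$, put $Y=Q$. Otherwise $e$ lies on a segment of $P$ between consecutive visits to $V(Q)$. Add to $Q$ the shorter part of this segment from one of its ends up to and including $e$, and let $Y$ be a spanning tree of the result containing $e$. In both cases $Y$ has at most $2g$ edges and maximum degree at most three. Moreover, some subpath $P'$ of $P$ has both ends in $V(Y)$ and at least $\Lambda/4$ edges outside $Y$.

There are at most $d^6$ choices of the six indices. For each choice, the possible trees $Y$ have total weight at most $r^{5g}w_x$. Split $P'$ at its visits to $V(Y)$ into edges of $Y$ and excursions. There are at most $4^g$ patterns of types and lengths. For a fixed pattern, the total weight of the excursions is at most the sum of the entries of a product of matrices indexed by $V(Y)$. An edge of $Y$ gives a factor of norm at most three. By (3), an excursion of length $j$ gives a factor of norm at most $2\theta^{8j/9}$. So F5 contributes at most
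$$d^6r^{5g}w_x\cdot4^g\cdot3g\cdot6^g\theta^{2\Lambda/9}\le2^{-g}w_x.$$
Thus Lemma 2.2 provides lists with all the stated properties.

**Choosing classes.** Put each edge in a uniformly random class from its list, and let $G_i$ be the resulting graph of class $i$. We consider two kinds of bad events. The first is that a degree in $G_i$ is not $(1\pm4\varepsilon)k$. The second is that
$$e_{G_i}(S,T)>k|S||T|/n+3\varepsilon kz,$$
where $S,T$ are disjoint, $L_i[S,T]$ is connected and $z=|S|+|T|$.

By Chernoff's bound and F2, their probabilities are at most $2e^{-\varepsilon^2k/20}$ and $e^{-\varepsilon^2kz/20}$. They involve at most $2k^2$ and $2k^2z$ edges, respectively. Each edge is involved in at most $4k$ events of the first kind, and at most $2k(8k^2)^z$ of the second kind for each $z$. So Lemma 2.1 applies with $\beta=k^{-2}$.

Summing over components gives the same upper bound for all disjoint $S,T$. Averaging over a random bipartition of the vertices then gives, for all $S,T$,
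$$e_{G_i}(S,T)\le k|S||T|/n+6\varepsilon k(|S|+|T|). \tag{4}$$

**Correcting the degrees.** For each vertex $v$ and each class $i$ shared by $s,s'$, we choose integers $f_{i,s}(v)$ and $f_{i,s'}(v)$ with sum $d_{G_i}(v)$. Start with values as equal as possible. The resulting degrees of $v$ in $H_1,\dots,H_m$ differ from the required ones by at most $5\varepsilon bk$, and these errors sum to zero. By the max-flow min-cut theorem, they can be cancelled by an integer flow in $\Gamma$ with at most $\lceil5\varepsilon bk\rceil$ on each edge.

Since $n$ is even, the edges $i$ of $\Gamma$ for which $\sum_vf_{i,s}(v)$ is odd now form a graph with even degrees. Add a unit circulation along these edges for one vertex $v$. All the sums become even, and
$$|f_{i,s}(v)-d_{G_i}(v)/2|\le k/1000.$$

By (4), every nontrivial cut of $G_i$ has at least $0.4k$ edges. So $G_i$ is connected, and deleting $z\ge1$ vertices leaves at most $3z$ components. Also by (4), the left side of (2) for $f=f_{i,s}$ is at least $0.2k(|S|+|T|)$. Hence $G_i$ splits into two graphs with degrees $f_{i,s}$ and $f_{i,s'}$.

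This defines the graphs $H_s$. Property B1 follows from (4), B2 from F3 and F4, and B3 from F5. ∎

## 4 An absorber for edge-colourings

Sections 4–6 work in the setting of Theorem 3.1. Implicit constants depend only on $r$.

The *internal colours* are the binary strings of length $h$, and will be used on $H$. The edges of $M_j$ have *external colour* $j$. A *pair* consists of two distinct colours, at least one of them internal. A pair of the form $\{\tau0,\tau1\}$ is a *twin pair*, and all other pairs are *ordinary*. For a nonempty string $\sigma$, we obtain $\sigma^-$ by deleting its last bit, and $\bar\sigma$ by changing that bit.

Put $\ell=2\lceil\log^2n\rceil$. A *thread* is a path of length $\ell$ or $\ell+1$ whose interior vertices are new when it is added. Its two ends may coincide.

**Lemma 4.1.** *Let $\mu_0,\mu_1$ be perfect matchings on a nonempty set $S$.*

1. *There is a matching $\nu$, disjoint from both, such that $\nu\cup\mu_0$ and $\nu\cup\mu_1$ are Hamilton paths on $S$ with the same ends.*
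2. *If $\mu_0\ne\mu_1$, there is a matching $\nu$, disjoint from both, such that each $\nu\cup\mu_i$ consists of two paths, and the four ends are paired differently for $i=0$ and $i=1$.*

*Proof.* If $uv\notin\mu_0\cup\mu_1$, we may put $uv$ in $\nu$, delete $u,v$, and match their former partners to each other in each $\mu_i$. For part 1, repeat this until two points remain.

For part 2, fix $w$ with $\mu_0(w)\ne\mu_1(w)$, and repeat until four points remain, always choosing $u,v$ outside $\{w,\mu_0(w),\mu_1(w)\}$. This is possible because $\mu_0\cup\mu_1$ has no triangle. ∎

### 4.1 Linking structures

Let $T$ be a set of even size. Take a sorting network with inputs $T$ and an even number $O(|T|\log^2|T|)$ of comparators [5], and join its outputs in pairs. View the comparators as vertices of degree four. Replace each edge joining two outputs by an odd thread, and every other edge by an even thread. We call the result a *linker* with *terminals* $T$. Each comparator can pass its two inputs to its two outputs in either order, so the linker has the following property.

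**(L)** For every perfect matching on $T$, the linker decomposes into trails of odd length joining the matched pairs.

Write $V_2$ and $V_4$ for its sets of vertices of degree two and four. By (L), $|V_2|+2|V_4|$ is even, so both sets have even size.

Let $W$ be a set of even size at most $n$. For each string $\sigma$ of length at most $h-2$, in order of length, add a linker $K_\sigma$ with terminals $T_\sigma$ and otherwise new vertices. Give its edges the *label* $\sigma$. The terminal sets are
$$T_\emptyset=W,\qquad T_{\sigma0}=T_{\sigma1}=T_\sigma\cup V_2(K_\sigma)\cup V_4(K_{\sigma^-}),$$
where the last term is omitted if $\sigma$ is empty.

For $\tau$ of length $h-1$, add two new terminals $w_\tau,w'_\tau$ to $T_\tau$. Build a linker with label $\tau$ in which each comparator is replaced by the following *switch*.

Take a cycle $Z$ of length $2\ell$, with perfect matchings $\mu_0,\mu_1$. In *state* $i$, the matching $\mu_i$ has label $\tau$ and the other has label $\bar\tau$. Add an even thread labelled $\tau$ for each pair given by Lemma 4.1(2). Add an even thread labelled $\bar\tau$ for each pair given by Lemma 4.1(1).

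The edges labelled $\tau$ form two paths. Their ends can be named so that the paths join $a_1b_1,a_2b_2$ in state 0 and $a_1b_2,a_2b_1$ in state 1. Thus the switch acts as a comparator. The total length of the two paths is the same in both states. We can therefore assign parities to the four ends so that each of the four possible paths has length congruent to the sum at its ends. Adjust the parities of the adjoining threads by these values, so that all terminal-to-terminal trails remain odd.

The edges of a switch labelled $\bar\tau$ form one path, whose ends and vertex set do not depend on the state. Splice all these paths in series into one of the terminal threads of the linker for $\bar\tau$. Join them by threads labelled $\bar\tau$, preserving the total parity.

Let $K_\tau$ be the graph of all edges labelled $\tau$. It satisfies (L), where the decomposition is obtained by choosing the states of its own switches. The switches for $\bar\tau$ affect neither the ends nor the lengths of its trails. Initially all switches are in state 0.

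The union $K$ of all these graphs is the *absorber*. It has $|W|(\log n)^{O(1)}$ vertices. Assign to each vertex a set $C(v)$ of internal colours as follows.

- If $v\in W$, then $C(v)$ contains all internal colours.
- $C(w_\tau)=\{\tau0\}$ and $C(w'_\tau)=\{\tau1\}$.
- If $v$ is on the cycle of a switch for $\tau$, then $C(v)$ consists of the colours beginning with $\tau^-$.
- For any other vertex introduced in $K_\sigma$, the set $C(v)$ consists of the colours beginning with $\sigma$.

Counting the linkers at each vertex gives $d_K(v)=|C(v)|$ for $v\notin W$, and $d_K(v)=r-1$ for $v\in W$.

### 4.2 The absorbing property

**Lemma 4.2.** *Suppose that $K\subset H$, and that $E(H)\setminus E(K)$ is properly coloured with internal colours so that no colour of $C(v)$ appears at $v\in V(K)\setminus W$. Suppose also that each twin pair $\{\tau0,\tau1\}$ forms no cycle, and forms a path from $w_\tau$ to $w'_\tau$. Then the colouring extends to a 1-factorization of $H$ in which*

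1. *every twin pair forms a Hamilton cycle, and*
2. *no ordinary pair forms, inside $K$, a cycle or a path between two vertices of $W$.*

*Proof.* Regard the given colours as labels. We lengthen the labels on $K$ one bit at a time. At stage $t$, all labels have length at least $t$, and for each $\sigma$ of length $t$ the edges whose labels begin with $\sigma$ form a $2^{h-t}$-regular spanning graph $F_\sigma$. By construction, every vertex is of one of the following kinds.

- A terminal of $K_\sigma$. It meets one edge of each linker whose index begins with $\sigma$, and exactly one further edge of $F_\sigma$, its *input edge*.
- A non-terminal vertex of $K_\sigma$. Its other edges in $F_\sigma$ already have a next bit, and half of these bits are 0.
- A vertex of $V_4(K_{\sigma^-})$. The same holds for its edges in $F_\sigma$, apart from two edges of $K_{\sigma^-}$.
- Any other vertex. All its edges in $F_\sigma$ already have a next bit, and half of these bits are 0.

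First give a next bit to each edge of $F_\sigma$ from an earlier linker, using opposite bits at each vertex of the third kind. Each edge meets at most one such vertex, so this is possible. At the last stage, also give different bits to the second and fourth edges of every thread of an earlier linker. These edges meet no vertex of the third kind.

The *type* of a terminal is the next bit of its input edge. Sum the degrees in the graph of edges of $F_\sigma-E(K_\sigma)$ with next bit 0. The result is
$$2^{h-t-1}n-\tfrac12\sum_{v\notin T_\sigma}d_{K_\sigma}(v)-|T_\sigma|+\#\{\text{terminals of type }0\}.$$
The second term is even by (L). Hence each type occurs an even number of times.

If $t<h-1$, match terminals of equal type and apply (L). Assign bits alternately along each trail, starting and ending with the bit opposite to that type. This completes the stage.

If $t=h-1$, then $F_\sigma-E(K_\sigma)$ is a union of paths between terminals, together with isolated vertices. An even number of these paths have ends of different types, and the path from $w_\sigma$ to $w'_\sigma$ is one of them. So the paths can be arranged cyclically with consecutive ends of equal type. Realize this arrangement by (L), and colour the new paths alternately. This proves part 1.

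For part 2, consider a cycle or a path between vertices of $W$ in $K$. Choose one of its edges whose original label is longest. The interior vertices of a thread meet other edges of $K$ only if those edges have longer original labels. So our cycle or path contains a whole thread, or is the cycle $Z$ of a switch.

Threads with labels of length $h-1$ are coloured by twin pairs. The other threads are not two-coloured, by our choice on their second and fourth edges. Finally, $Z$ contains both colours of a twin pair, at the two ends of any even thread in its switch. ∎

## 5 Embedding the absorber and the merging gadgets

Call a walk *short* if it has length $O(\Lambda)$. Since $\delta\ll1/r$, every short walk below has length less than $g/10$. By A2, we have the following.

**(U)** A short reduced walk in $H\cup M_j$ is a path, and its edges belong to every short walk in $H\cup M_j$ with the same ends.

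Form an auxiliary graph by joining two vertices if some $H\cup M_j$ has a path of length at most $\Lambda$ between them. The words *distance* and *ball* refer to this graph. With $D=r^{2\Lambda}$, a ball of radius $R$ has at most $D^R$ vertices. Let $s_R(X)$ be the largest number of vertices of $X$ in a ball of radius $R$.

A graph $F\subset H$ is *$R$-convex* if it contains every path of $H$ of length at most $R\Lambda$ whose ends are in $V(F)$.

### 5.1 Adding well-separated paths

A walk has *type* 0 if it is a reduced walk in $H$, and type $j\ge1$ if it alternates between $M_j$ and $H$. A *request* at a set $X$ specifies a type $j$, a length, and two directed edges with tails in $X$, called *stubs*. For $j=0$, the stubs lie in $H$ and the length is $\ell$ or $\ell+1$. For $j\ge1$, they lie in $M_j$ and the length is $\ell+1$. A walk of this type and length *fulfils* the request if it begins with one stub and ends with the reverse of the other.

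**Lemma 5.1.** *Let $10^5\le R=O(1)$, and put $R'=R/1000$ and $t_0=R\Lambda/10$. Suppose that $s_R(X)\le D^{50}$, and consider requests at $X$ with distinct stubs. Call a position on a walk deep if it is more than $t_0$ steps from both ends. The requests can be fulfilled so that every deep position has distance greater than $2R'$ from $X$, from all other walks, and from all positions more than $t_0$ steps away on its own walk.*

*Proof.* By A1, every set of at most $n$ vertices in the bipartite double cover of $H$ is $0.48$-expanding. By Cheeger's inequality, all nontrivial eigenvalues of $H$ have absolute value at most $0.9r$.

A *free walk* is a uniformly random walk of a given type with a given first edge. Free walks of type $j\ge1$ therefore mix in $O(\log n)$ steps. So do those of type 0. To see this, let $N$ reverse directed edges, and let $\Pi$ average over the directed edges with a common tail. A step is given by $NP$, where $P=\Pi-(I-\Pi)/(r-1)$, and $\|PNP\|\le0.9+3/(r-1)$ on vectors with sum zero.

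Fulfil each request uniformly and independently. Consider an initial and a final segment of one walk that leave a gap of at least $\ell/3$. By mixing, their joint law is at most twice that of two independent free walks. By (U), after any $t_0$ steps a free walk is at a specified vertex with conditional probability at most
$$(r-1)^{-t_0/2+1}\le D^{-R/50}. \tag{5}$$
During those steps it moves a distance of at most $R/10$.

Say *near* for "at distance at most $2R'$". Take one bad event for each walk and one for each pair of walks, recording failures of the conclusion. Fix a walk $Q$. We bound the expected number of failures involving it.

- *A deep position of $Q$ is near $X$, or near a non-deep position of another walk.* Condition on the other walks and apply (5). A ball of radius $R/10+2R'$ contains at most $\ell D^{51}$ relevant vertices and positions.
- *Two positions of $Q$ violate the conclusion.* They divide $Q$ into three segments. Use the longest as the gap and apply (5).
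- *A deep position of another walk is near $Q$.* Condition on $Q$, and fix a vertex $w$ near it, a type, and a time $t\ge t_0$. Reversing walks shows that the sum, over all stubs of that type, of the probability that the free walk is at $w$ at time $t$ is at most $r^2D^{50-R/50}$. Indeed, the reversed walks start at $w$ and end in $X$, so (5) applies.

The total is at most $D^{53+2R'-R/50}<1/6$. Lemma 2.1, with $L=2$, completes the proof. ∎

We record two consequences. Let $X'$ consist of $X$ and the vertices of the new walks.

- **C1** Take two positions, or vertices of $X$, at distance at most $2R'$. Either a short subwalk of one new walk joins them, or subwalks of length at most $t_0$ join them to two vertices of $X$ at distance at most $R$. Moreover, if each vertex has at most $u\ge1$ stubs, then $s_{R'}(X')\le2u\ell\,s_R(X)$.
- **C2** Suppose that all requests have type 0, that $X=V(F)$ for an $R$-convex graph $F$, and that no stub is an edge of $F$. Then the new walks are internally disjoint threads with interiors outside $X$, and their union with $F$ is $R'$-convex.

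C1 is immediate from the lemma. For C2, attach abstract disjoint threads to $F$ and map the resulting graph to $H$. This map is injective on the edges at each vertex. Suppose that the images of two vertices are joined by an $H$-path $\pi$ of length at most $R'\Lambda$, possibly zero. By C1 and convexity, the two vertices are joined by a short path in the abstract graph. Its image is reduced, so it equals $\pi$ by (U). This proves both assertions.

### 5.2 The construction

We build a subgraph of $H$ in $2h+3$ generations, keeping it $R$-convex with $s_R\le D^{50}$. We start with $R=R_0=1000^{3h}$, and divide $R$ by 1000 in each generation.

**Step 1: the absorber and the thetas.** A *theta* consists of three odd threads between two distinct vertices. For three internal colours $x_1,x_2,x_3$, its $i$th thread is coloured $x_i,x_{i+1},x_i,\dots,x_i$, with indices modulo three. *Flipping* the theta exchanges the two colours on each thread. Both colourings are proper and have no two-coloured cycle. They give the same set $C(v)$ of colours at each vertex $v$.

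For a pair $p$, a vertex $v$ of $K$ or of a theta is a *$p$-exit* if $|C(v)\cap p|=1$. Let $|W|$ be an even integer closest to $nD^{-2R_0-2}$. For each ordinary pair $p$ and each $p$-exit $v$ of $K$, take a theta $\Theta_{p,v}$ using exactly one colour of $p$. Let $\Sigma$ be the disjoint union of $K$ and these thetas. Then $|V(\Sigma)|\le D|W|$.

We can build $\Sigma$ from isolated vertices by adding threads in $h$ generations. The thetas and switch cycles come in the first generation, and the threads with labels of length $t$ in generation $t+1$. Place the isolated vertices greedily at mutual distance greater than $2R_0$. Then embed the threads by Lemma 5.1 and C2.

Let $R_1$ be the resulting radius. By C1, we have $s_{R_1}(V(\Sigma))\le D$, and any two vertices of $\Sigma$ at distance at most $R_1$ are joined by a short path in $\Sigma$.

**Step 2: leaving $\Sigma$.** Paths that leave $\Sigma$ along different external matchings may initially be very close to each other. We colour the region in which this can happen all at once.

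A *$j$-arm* is a walk of type $j\ge1$ and length at most $R_1\Lambda/5$ that starts in $\Sigma$ with an edge of $M_j$.

**Claim 5.2.** *Let $\pi$ be an $H$-path of length at most $R_1\Lambda/5$ starting at the end of an $i$-arm $\alpha$. Then $\pi$ avoids $\Sigma$. If $\pi$ finishes at the end of a $j$-arm $\beta$, then*
$$|E(\pi)|\le|E(\alpha)|+|E(\beta)|+\Lambda.$$
*If in addition $\alpha$ has more than $\Lambda$ external edges, then $i=j$, and the two arms agree up to and including their last external edges.*

*Proof.* If $\pi$ met $\Sigma$, the ends of $\alpha$ would be joined by a short walk in $H$, contrary to (U).

The starts of $\alpha$ and $\beta$ are joined by a short path $\gamma$ in $\Sigma$. Since $\pi$ avoids $\gamma$, comparing $\pi$ with $\alpha^{-1}\gamma\beta$ by A3 gives the length bound. Under the last hypothesis, comparing $\alpha$ with $\gamma\beta\pi^{-1}$ gives $i=j$. By (U), the reduced walk $\gamma\beta$ is then obtained from $\alpha\pi$ by cancelling $H$-edges at the junction. So $\gamma$ is trivial, and the last assertion follows. ∎

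Let $Y$ be the set of ends of arms of length between $1$ and $10\Lambda$. Let $J$ be the union of all $H$-paths of length at most $R_1\Lambda/5$ with both ends in $Y$. By the claim, each of these paths has length at most $21\Lambda$.

Consider an $H$-path of length at most $R_1\Lambda/10$ with ends in $V(J)$. At each end outside $Y$, there are two directions in which $Y$ is reached within $21\Lambda$ steps. So the path extends to one of the paths defining $J$. It follows that $J$ is $(R_1/10)$-convex and has no path longer than $21\Lambda$. By A2, it is a forest. By the claim, no $H$-path of length at most $R_1\Lambda/10$ joins $J$ to $\Sigma$.

Add $J$ and colour it properly with internal colours. At each $v\in V(\Sigma)\setminus W$, add all remaining edges of $H$, and give them the internal colours outside $C(v)$. By convexity, these are pendant edges with distinct new ends. The resulting graph is $R$-convex for $R=R_1/1000$, and has $s_R\le D^{32}$.

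Let $v$ be a $p$-exit, where $p=\{x,y\}$ and $x\in C(v)$. We define its *$p$-strand*. If $y$ is internal, the strand is the pendant edge of colour $y$ at $v$. If $y$ is external, it is the arm of length $10\Lambda$ from $v$ whose $H$-edges have colour $x$. This arm exists because $J$ contains all $H$-edges at the end of each arm of odd length less than $10\Lambda$.

**Step 3: links.** To *link* two $p$-exits is to join the ends of their strands by a path, called a *$p$-link*, so that the whole path between the exits alternates in the colours of $p$.

Fix a pair $p$ and a theta using a colour of $p$. In each of its two colourings, the edges with colours in $p$ form paths on the same vertex set. These paths give two perfect matchings $\mu_0,\mu_1$ on the $p$-exits of the theta.

If the theta is some $\Theta_{p,v}$, then $\mu_0\ne\mu_1$, and we link exits according to Lemma 4.1(2). This produces two paths, the *main path* and the *side path*. Flipping the theta reconnects their four ends differently. We link one end of the side path to $v$.

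For any other theta, we link exits according to Lemma 4.1(1). This produces one *main path*, whose ends and vertex set are unchanged by flipping. Finally, we link all main paths for $p$ in series into one path, the *$p$-spine*. Each $p$-exit is used by at most one $p$-link.

First embed the links for pairs containing an external colour, by Lemma 5.1. Their stubs are distinct by Claim 5.2. We check that they have new, disjoint interiors, and that adding their $H$-edges preserves convexity.

Suppose that an interior position $u$ of a link is joined to an old vertex or a link position $u'$ by an $H$-path $\pi$ of length at most $R'\Lambda$. If a short subwalk of one link joins them, it equals $\pi$ by (U). Otherwise $u$ is not deep, so it ends an arm with more than $5\Lambda$ external edges. Every old vertex is within $21\Lambda$ steps in $H$ of $\Sigma$ or $Y$, so Claim 5.2 shows that $u'$ is not old. Thus $u'$ also ends an arm extending a strand. The claim shows that the two arms extend the same strand and have the same last external edge. In all cases, $u$ and $u'$ are the same position or the ends of one $H$-edge of a link, as required.

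Now embed the links for pairs of internal colours, by Lemma 5.1 and C2. The colouring stays proper. Indeed, at the leaf of a pendant edge of colour $y$, the only link that can start with colour $x$ is one for $\{x,y\}$.

**Step 4: chains.** Consider a twin pair $\{\tau0,\tau1\}$. Its edges currently form disjoint paths. To see this, note that a two-coloured cycle cannot use an internal link for another pair, that $J$ and the $H$-edges of external links form separate forests, and that the links for this pair lie on its spine. The vertices $w_\tau,w'_\tau$ end different paths, since their strands for this pair were not linked.

Using Lemma 5.1 and C2, join all these paths into a single path from $w_\tau$ to $w'_\tau$, by threads coloured alternately $\tau0,\tau1$. Do this for all twin pairs at once, and call the new threads *chains*.

The subgraph of $H$ built so far is the *core*. Its edges outside $K$ are *fixed*. Let $C^*(v)$ consist of the colours of the fixed edges at $v$, together with $C(v)$ if $v\in V(K)$. Each $C^*(v)$ is now a union of twin pairs.

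**Step 5: balancing.** We finally add threads whose edges receive labels shorter than $h$. Let $m_\sigma(v)$ count the colours in $C^*(v)$ beginning with $\sigma$, together with the balancing edges at $v$ whose labels begin with $\sigma$.

For $t=h-2,\dots,0$ in turn, and for each $\sigma$ of length $t$, create $|m_{\sigma0}(v)-m_{\sigma1}(v)|$ stubs at each vertex $v$. Label them by whichever of $\sigma0,\sigma1$ has the smaller count. Both $\sum_vm_{\sigma0}(v)$ and $\sum_vm_{\sigma1}(v)$ are even, so these stubs can be paired. Join each pair by a thread of suitable parity, labelled alternately $\sigma0,\sigma1$, using Lemma 5.1 and C2.

By induction, once $\sigma$ has been treated, $m_\sigma(v)$ is zero or a power of two, and is at most $2^{h-|\sigma|}$. In particular, enough unused edges are always available as stubs. At the end, $m_{\sigma0}(v)=m_{\sigma1}(v)$ whenever $|\sigma|<h$.

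Let $E_\sigma$ be the set of balancing edges with label exactly $\sigma$. It is a star forest, since each of its edges has an end meeting no other edge of $E_\sigma$.

By C1, the bound $s_R\le D^{50}$ holds throughout. Every ball of the final radius has more than $D^{51}$ vertices by A2, so the whole construction uses $o(n)$ vertices.

### 5.3 Fixed edges are rare

For an ordinary pair $p$, let $X_p$ consist of the vertices on $p$-links and the vertices $v\in V(\Sigma)$ with $C(v)\cap p\ne\emptyset$. Note that $W\subset X_p$.

A *potential $p$-path* is a path avoiding $X_p$ and $E(K)$ whose edges can be given the colours of $p$ alternately. Here fixed and external edges must keep their colours, and edges of $H$ must receive internal colours.

**Lemma 5.3.** *A potential $p$-path of length $1000\Lambda$ has at most $25\Lambda$ fixed edges.*

*Proof.* Suppose first that both colours are internal. By convexity of the core, the fixed edges of the path form a subpath. This subpath has no edge of $\Sigma$. It does not contain two consecutive edges of a link or chain, since that thread would be a $p$-link. After removing at most two edges from each end, it therefore lies in $J$, in a star of pendant edges, or in one $H$-edge of an external link. Its length is at most $21\Lambda+4$.

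Now let $p=\{x,j\}$ with $j$ external. Let $\pi$ be the subpath between the first and last core vertices. Apply C1 to the ends of $\pi$, going back through Steps 4 and 3, and then use the definition of $J$ and Step 1. We obtain a short walk between these ends whose external edges lie in at most two subpaths of links and two arms of length at most $10\Lambda$.

Each of the link subpaths shares at most one $M_j$-edge with $\pi$. Otherwise, by (U), it would share an $H$-edge too, and would belong to a $p$-link. By A3, the path $\pi$ thus has at most $\Lambda+2+10\Lambda$ external edges. Since $\pi$ alternates, the lemma follows. ∎

## 6 Colouring the remaining edges

The goal of this section is the following lemma.

**Lemma 6.1.** *The colouring of the fixed edges extends to a proper colouring of $E(H)\setminus E(K)$ satisfying the hypotheses of Lemma 4.2, in which no ordinary pair $p$ forms a cycle avoiding $X_p$.*

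### 6.1 Random networks

All rounds of the proof use the same model. A *network* has a set of *ports*, each located at a vertex of $H$, with at most $r$ at any vertex. Some disjoint pairs of ports are joined by *wires*. The ports are also partitioned into *boxes*. Each box has its own independent random variable, which determines a matching, not necessarily perfect, on its ports.

Let $N$ be the adjacency matrix of the wires, and let $P(\omega,\omega')$ be the probability that $\omega,\omega'$ are matched in a box. Both matrices are symmetric and have row sums at most one.

A *route* is a sequence of *steps* $(\omega_i,\omega'_i)$ with $P(\omega_i,\omega'_i)>0$, where each $\omega'_i\omega_{i+1}$ is a wire. Its *weight* is $\prod_iP(\omega_i,\omega'_i)$, and it is *active* if all its steps are matched. If its steps lie in distinct boxes, its weight is the probability that it is active.

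**Lemma 6.2.** *Let $L\ge D$ and $2^k\ge(LD^R)^{100}$. Consider at most $D$ networks, which may share variables, each satisfying the following.*

- **D1** *Every box has at most $L$ ports, every entry of $P$ is at most $1/2$, and $\|PNP\|\le1-1/L$.*
- **D2** *A route with at most $k$ steps uses distinct boxes, and is determined by its first and last ports.*

*Then there is an outcome in which no active route has $L^2$ steps, and any two steps at least $k$ apart on an active route lie in boxes at distance greater than $R$.*

*Proof.* Call a route with distinct boxes *bad* in either of two cases:

1. it has $L^2$ steps;
2. it has between $k$ and $L^2$ steps, and its last port is wired to a box within distance $R$ of its first box.

It suffices to make all bad routes inactive. Indeed, take a shortest active route violating the distance condition, and delete its last step. By D2 and minimality, its remaining boxes are distinct, so it contains a bad route. Once the distance condition holds, all active routes use distinct boxes.

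By D1, the bad routes of the first kind have total weight at most $Drne^{-L/3}$.

For the second kind, note that the routes with a fixed number $s\ge k/3$ of steps and fixed end ports have total weight at most $2^{-k/3}$. This follows by fixing all but the last $k/3$ steps and using D1 and D2.

Now fix a variable, a network, the number of steps, and the position at which the variable is used. The choices of that step have total weight at most $L$. One side of it has more than $k/3+1$ steps. Choose the other side first, at total weight at most one. The distance condition then leaves at most $rL^2D^R$ possibilities for the far port of the long side. Hence the bad routes of the second kind involving our variable have total weight at most
$$D\cdot L^4\cdot L\cdot rL^2D^R\,2^{-k/3}.$$
Together, the two bounds are less than $1/(3L^2)$, so Lemma 2.1 applies. ∎

### 6.2 Proof of Lemma 6.1

Call a path in $H$ *$a$-straight* if every path of length at most $a$ between two of its vertices, in any $H\cup M_j$, is one of its subpaths.

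Put $L_0=D^{10R_0}$ and $L_{t+1}=L_t^5$. Put $k_{h+1}=0$, and choose $k_h,\dots,k_0$ in this order so that
$$1000\Lambda\le k_t=O(\Lambda),\qquad 2^{k_t}\ge\big(L_tD^{4k_{t+1}/\Lambda+1}\big)^{100}.$$
In round $t$ we apply Lemma 6.2 with $L=L_t$, $k=k_t$ and $R=4k_{t+1}/\Lambda+1$.

After round $t<h$, we will have edge-disjoint graphs $B_\sigma$, indexed by the strings of length $t$. They cover all non-core edges of $H$ except the balancing edges with labels longer than $t$, and satisfy the following.

- **E1** Each $v\notin W$ has degree $2^{h-t}-2m_{\sigma0}(v)$ in $B_\sigma$.
- **E2** $B_\sigma$ is decomposed into $4k_{t+1}$-straight paths of length at most $4L_t^2$, with both ends in $W$.

**Round 0.** Let $B_\emptyset$ consist of all edges of $H$ not used in Section 5. Then E1 holds, and each vertex of $W$ has degree one. Let $U$ be the set of its other non-isolated vertices. Their degrees are even and at least $r/2$, because $m_\emptyset(v)$ is zero or an even power-of-two value at most $r$.

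We claim that every nonempty $S\subset U$ is $\phi$-expanding in $B_\emptyset$, where $\phi=|W|/(rn)$. If $|S|\le n/3$, then A1 shows that at least $r|S|/10$ edges leave $S$. If $n/3<|S|\le2n/3$, the claim follows from A1, since only $o(n)$ edges were removed from $H$. If $|S|>2n/3$, put $S'=U\setminus S$. At least $2|S'|$ edges leave $S'$. The $|W|$ edges at $W$ have distinct other ends, all in $U$, so at most $|S'|$ of them end in $S'$. Hence at least $|W|$ edges leave $S$, proving the claim.

The box at $v\in U$ consists of the half-edges at $v$, with a uniformly random perfect matching. The wires are the edges of $B_\emptyset[U]$. Property D2 follows from (U).

For D1, let $\Pi$ average over each box. Then $P=\Pi+E$, where $E\Pi=\Pi E=0$ and $\|E\|\le1/2$. Cheeger's inequality gives $\|\Pi N\Pi\|\le1-\phi^2/2$. Suppose that $\|f\|=1$ and $\|PNPf\|^2=1-\eta$. Then $\|Ef\|$ and $\|ENPf\|$ are both at most $\sqrt\eta$, so
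$$1-\eta\le\|PNPf\|\le1-\phi^2/2+2\sqrt\eta.$$
Thus $\eta\ge\phi^4/36$, which gives D1.

Take the outcome from Lemma 6.2. The matchings decompose $B_\emptyset$ into trails. None is closed, since a closed trail gives arbitrarily long active routes. So the trails end in $W$ and have length at most $4L_0^2$.

Suppose that two positions on one trail are joined by a path of length at most $4k_1$ in some $H\cup M_j$. By Lemma 6.2, the part of the trail between them is short. By (U), it equals that path. Hence the trails are straight paths, and E2 holds.

**Rounds $1\le t<h$.** For each $\sigma$ of length $t-1$, give the edges of each path of $B_\sigma$ the bits 0 and 1 alternately. Choose between the two possibilities uniformly and independently. Let $B_{\sigma i}$ consist of the edges with bit $i$, together with $E_{\sigma i}$. The degree of $v\notin W$ in this graph is
$$2^{h-t}-m_{\sigma i}(v)+d_{E_{\sigma i}}(v)=2^{h-t}-2m_{\sigma i0}(v),$$
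so E1 holds for every outcome.

The network for $\sigma i$ has one box for each path of $B_\sigma$, with a port at each interior vertex. The edges with bit $i$ give the matching. Each port at $v$ accounts for exactly one edge of $B_{\sigma i}$ at $v$. So at each $v\notin W$ we can pair up, arbitrarily, the ports and the incident edges of $E_{\sigma i}$. Following these pairings defines the wires. Each wire uses at most two edges, because $E_{\sigma i}$ is a star forest.

On each box, $P$ is half the adjacency matrix of a path. Therefore
$$\|P\|\le\cos\big(\pi/(4L_{t-1}^2)\big)\le1-1/L_t, \tag{6}$$
and D1 holds.

A route with at most $k_t$ steps traces a reduced walk of length at most $4k_t$. No two consecutive edges of this walk lie on the same path of $B_\sigma$. Straightness and (U) now give D2. As in round 0, Lemma 6.2 yields E2.

**Round $h$.** Colour each path of $B_\tau$ alternately with $\tau0,\tau1$, again independently at random. By E1, each $v\notin W$ receives every internal colour outside $C^*(v)$ exactly once, and receives no colour in $C^*(v)$. Each twin pair forms the path from Step 4 together with paths between vertices of $W$. So every outcome satisfies the hypotheses of Lemma 4.2.

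Define a network for each ordinary pair $p$. For each internal $x\in p$ and each path of $B_{x^-}$, take a box with a port $(v,x)$ at each interior vertex $v\notin X_p$. The edges of colour $x$ give the matching. Since $p$ is not a twin pair, different boxes have different variables.

To find the wire at $(v,x)$, continue from $v$ with the other colour of $p$. Follow fixed and external edges alternately until the next required colour is represented by a port. This may happen immediately. If the walk reaches $X_p$ first, leave $(v,x)$ unwired.

The matrices of the boxes are principal submatrices of path matrices as in (6), so D1 holds. A route traces a reduced walk whose short subwalks are potential $p$-paths. By Lemma 5.3, any $1000\Lambda$ consecutive edges include at least $475\Lambda$ steps. Thus a route with at most $k_h$ steps has length at most $4k_h$. No two consecutive edges lie on the same path of any $B_\tau$, since $p$ is ordinary. Straightness and (U) again give D2.

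Take the outcome from Lemma 6.2. A $p$-coloured cycle avoiding $X_p$ would have length greater than $g$, so it would contain a step by Lemma 5.3. It would then give arbitrarily long active routes, a contradiction. ∎

## 7 Perfect 1-factorizations

*Proof of Theorem 3.1.* Carry out the construction of Section 5, and apply Lemmas 6.1 and 4.2. We obtain a 1-factorization of $H$ in which every twin pair forms a Hamilton cycle.

Let $p$ be an ordinary pair, and let $Q$ be a $p$-coloured cycle. We claim that $Q$ contains the $p$-spine or the side path of some $\Theta_{p,v}$. By Lemma 6.1, the cycle meets $X_p$. Links lead along strands to exits, so $Q$ contains a vertex $u\in V(\Sigma)$ with $C(u)\cap p\ne\emptyset$. If $u$ is in a theta, then it lies on a main path or a side path, and we are done.

Suppose that $u\in V(K)$. Then $Q$ contains a $p$-exit of $K$. Otherwise $p\subset C(u)$, and on following $Q$ from $u$ we could leave $K$ only through the single outside edge at a vertex of $W$. This would give a cycle or path excluded by Lemma 4.2(2). Any $p$-exit $v$ of $K$ is linked to the side path of $\Theta_{p,v}$, which proves the claim.

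Now consider the thetas $\Theta_{p,v}$ one at a time. Flip a theta exactly when its main and side paths lie on different $p$-coloured cycles. The flip reconnects their four ends differently while covering the same vertices, so it merges those two cycles. The main paths of all unprocessed thetas remain on one cycle. By the claim, at the end this is the only $p$-coloured cycle.

For any other pair, such a flip either changes nothing or replaces a main path by a path with the same ends and vertex set. It therefore does not change the vertex sets of that pair's cycles. We may thus treat the ordinary pairs in turn, after which every pair forms a Hamilton cycle. ∎

*Proof of Theorem 1.2.* Choose $c\ll\kappa\ll\theta\ll\delta\ll1/r\ll1$, with $r$ a power of two, and put $C=1/\theta$. Let $H_1,\dots,H_m$ be given by Theorem 3.2.

Apply Theorem 3.1 to $H_1$ with $q=0$. Keep $r-t$ of its factors, and add one of the other $t$ factors to each of $H_2,\dots,H_{t+1}$. For every $s\ge2$, we now have an $r$-regular graph $H'_s\subset H_s^+$.

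For $s=2,\dots,m$ in turn, apply Theorem 3.1 to $H'_s$, with all previously kept factors as $M_1,\dots,M_q$. Keep all $r$ new factors. Here $q\le d\le2^\Lambda$, and each $M_j$ lies in some $H_{s'}^+$ with $s'<s$. Hence B1–B3 imply A1–A3. The kept factors partition $E(G)$, and any two of them form a Hamilton cycle. ∎

## References

[1] N. Alon and Y. Roichman. Random Cayley graphs and expanders. *Random Structures Algorithms* 5, 1994.

[2] N. Alon and J. Spencer. *The Probabilistic Method*. Fourth edition, Wiley, 2016.

[3] N. Alon, B. Sudakov and A. Zaks. Acyclic edge colorings of graphs. *J. Graph Theory* 37, 2001.

[4] B. A. Anderson. Finite topologies and Hamiltonian paths. *J. Combin. Theory Ser. B* 14, 1973.

[5] K. E. Batcher. Sorting networks and their applications. *AFIPS Spring Joint Computer Conference*, 1968.

[6] B. Bollobás. The isoperimetric number of random regular graphs. *European J. Combin.* 9, 1988.

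[7] D. Bradač and O. Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043.

[8] A. Broder, A. Frieze, S. Suen and E. Upfal. Optimal construction of edge-disjoint paths in random graphs. *SIAM J. Comput.* 28, 1998.

[9] Y. Cheng and A. Sgueglia. The perfect 1-factorisation conjecture holds asymptotically. arXiv:2607.09459.

[10] F. Chung. *Spectral Graph Theory*. AMS, 1997; and Random walks and local cuts in graphs. *Linear Algebra Appl.* 423, 2007.

[11] N. Draganić, J. Kim, H. Lee, D. Munhá Correia, M. Pavez-Signé and B. Sudakov. Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions. arXiv preprint, 2025.

[12] N. Draganić, R. Montgomery, D. Munhá Correia, A. Pokrovskiy and B. Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603.

[13] P. Erdős and J. Spencer. Lopsided Lovász local lemma and Latin transversals. *Discrete Appl. Math.* 30, 1991.

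[14] A. Ferber and V. Jain. 1-factorizations of pseudorandom graphs. arXiv:1803.10361.

[15] H. N. Gabow. Using Euler partitions to edge color bipartite multigraphs. *Internat. J. Comput. Inform. Sci.* 5, 1976.

[16] S. Glock, L. Lichev and A. Sgueglia. A hitting-time version of Kotzig's conjecture in random graphs. arXiv:2611.02128.

[17] S. Glock and A. Sgueglia. On Kotzig's conjecture in random graphs. arXiv:2510.01949.

[18] B. Haeupler, B. Saha and A. Srinivasan. New constructive aspects of the Lovász local lemma. *J. ACM* 58, 2011.

[19] J. Hyde, N. Morrison, A. Müyesser and M. Pavez-Signé. Spanning trees in pseudorandom graphs via sorting networks. arXiv preprint, 2023.

[20] S. Janson. Random regular graphs: asymptotic distributions and contiguity. *Combin. Probab. Comput.* 4, 1995.

[21] J. H. Kim and N. C. Wormald. Random matchings which induce Hamilton cycles, and Hamiltonian decompositions of random regular graphs. *J. Combin. Theory Ser. B* 81, 2001.

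[22] A. Kotzig. Hamilton graphs and Hamilton circuits. In *Theory of Graphs and its Applications (Smolenice, 1963)*, 1964.

[23] A. Müyesser. Hamiltonicity of mildly pseudorandom regular graphs. arXiv:2609.35766.

[24] J. Nešetřil and N. C. Wormald. The acyclic edge chromatic number of a random $d$-regular graph is $d+1$. *J. Graph Theory* 49, 2005.

[25] W. T. Tutte. The factors of graphs. *Canad. J. Math.* 4, 1952.

[26] N. C. Wormald. Models of random regular graphs. In *Surveys in Combinatorics*, 1999.
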